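\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\up}{{\uparrow}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}

\title{Mean-field behavior of nearest-neighbor oriented percolation on the simple cubic lattice above $4+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove the infrared bound for nearest-neighbor oriented bond percolation on $\Z^d\times\Z_+$ in every dimension $d\ge5$, which is the whole range in which mean-field behavior is predicted. The bound is two-sided and has explicit constants. The same proof covers the body-centered cubic (BCC) lattice. To reach $\Z^5$, we identify the convolution inverse of the two-point function with the expected M\"obius function of the random order given by connectivity, and expand it in Betti numbers. The second and third terms of this expansion can be absorbed into the loss that the BK inequality makes in the first term.
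\end{abstract}

\section{Introduction}

\subsection{Motivation}

Oriented percolation goes back to Broadbent and Hammersley~\cite{bh}. Since the work of Obukhov~\cite{o80}, its critical exponents have been expected to take their mean-field values whenever the spatial dimension $d$ exceeds $4$. Sakai's hyperscaling inequalities~\cite{s02} show that this threshold cannot be lowered, provided that the exponents exist. Nguyen and Yang~\cite{ny} used the lace expansion~\cite{bs} to treat sufficiently spread-out models in $d>4$, and the nearest-neighbor model in unspecified high dimensions.

Explicit dimensions came much later. Chen, Handa and Kamijima~\cite{chk} repaired a step of the nearest-neighbor argument in~\cite{ny}, and proved the infrared bound on the BCC lattice for $d\ge9$. On the simple cubic lattice $\Z^d$, their method gives $d\ge183$; see \cite{k22} and \cite[Section~3.2]{chk}. By comparison, Hara and Slade~\cite{hs92} covered the full range $d\ge5$ for self-avoiding walk, while Fitzner and van der Hofstad~\cite{fh} reached $d\ge11$ for ordinary percolation.

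Here we cover the full range $d\ge5$ for oriented percolation on $\Z^d$. The difficulty lies in $\Z^5$. There the random-walk triangle $\ve_2^{(1)}$, defined below, is about $0.39$, against $0.0024$ on the nine-dimensional BCC lattice. The estimates in~\cite{chk} involve a geometric series whose ratio is at least $2\sqrt2\,\ve_2^{(1)}$, so they diverge on $\Z^5$.

Our proof has three ingredients. The first is an expansion whose $N$th term is an expected Betti number, bounded by $2^{-N}$ times a single ladder diagram. The second is a pointwise bound on the first and third terms \emph{together} by one bubble diagram (Lemma~\ref{lem:bubble}). The third is a Hilbert-space estimate in the time variable, in which the first-order error is evaluated at a real point instead of being bounded on the unit circle (Lemma~\ref{lem:disc}).

\subsection{Model}

Let $\mathcal N$ be either $\{\pm e_1,\dots,\pm e_d\}$, which generates $\Z^d$, or $\{\pm1\}^d$, which generates the BCC lattice $\LL^d$. Let $D$ be the uniform distribution on $\mathcal N$, and put
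\[
u_n=D^{*2n}(0),\qquad \ve_1^{(\nu)}=\sum_{n\ge\nu}u_n,\qquad \ve_2^{(\nu)}=\sum_{n\ge\nu}(n-\nu+1)u_n .
\]
For a space-time vector $x$, we write $t(x)$ for its time. We write $|x|$ for the Euclidean length of its spatial part, in units in which the elements of $\mathcal N$ have length one. A \emph{step} is an element of $\mathcal N\times\{1\}$. Let $q(a)=p/|\mathcal N|$ if $a$ is a step, and $q(a)=0$ otherwise. The bonds $(x,x+a)$ are occupied independently with probability $q(a)$. We call $x$ the tail and $x+a$ the head of this bond.

We write $x\to y$ if an oriented path of occupied bonds, possibly empty, leads from $x$ to $y$. With $o$ the origin, the two-point function and its Fourier--Laplace transform are
\[
\varphi_p(x)=\PP(o\to x),\qquad \hat\varphi_p(k,z)=\sum_x\varphi_p(x)e^{ik\cdot x}z^{t(x)},
\]
where $k\in[-\pi,\pi]^d$ is paired with the spatial part of $x$. Let $\mathcal C=\{x:o\to x\}$. The critical point $p_c$ is the supremum of the $p$ for which $\EE|\mathcal C|<\infty$. It is also the threshold for $\PP(|\mathcal C|=\infty)>0$ \cite{ab}. Let $m_p$ be the radius of convergence of $\hat\varphi_p(0,\cdot)$. The sequence $\sum_{t(x)=n}\varphi_p(x)$ is submultiplicative, so $m_p>1$ for $p<p_c$. Space-time convolution is denoted by $\star$, and its unit by $\delta$.

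\subsection{Main result}

As in~\cite{chk}, put $\mu_p(z)=(1-\hat\varphi_p(0,|z|)^{-1})e^{i\arg z}$.

\begin{theorem}[Infrared bound]\label{thm:main}
Let $d\ge5$, and consider nearest-neighbor oriented bond percolation on $\Z^d\times\Z_+$ or $\LL^d\times\Z_+$. For all $p<p_c$, $k\in[-\pi,\pi]^d$ and $1\le|z|<m_p$,
\begin{equation}\label{eq:main}
\frac{3/4}{|1-\mu_p(z)\hat D(k)|}\le|\hat\varphi_p(k,z)|\le\frac{7/5}{|1-\mu_p(z)\hat D(k)|}.
\end{equation}
In particular, $|\hat\varphi_p(k,z)|\le3/|1-e^{i\arg z}\hat D(k)|$. Moreover, $p_c\le1.023$.
\end{theorem}

\begin{corollary}
On both lattices and for every $d\ge5$, the triangle condition holds, that is, $\sum_y\varphi_{p_c}^{\star2}(y)\varphi_{p_c}(y-x)\to0$ as $x\to\infty$. Consequently,
\[
\EE|\mathcal C|\asymp(p_c-p)^{-1}\quad(p\uparrow p_c),\qquad \PP(|\mathcal C|=\infty)\asymp p-p_c\quad(p\downarrow p_c),
\]
and $\EE[1-e^{-h|\mathcal C|}]\asymp h^{1/2}$ at $p_c$ as $h\downarrow0$.
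\end{corollary}

\begin{proof}
The function $|1-e^{i\theta}\hat D(k)|^{-1}$ belongs to $L^3(dk\,d\theta)$ when $d>4$. By Parseval's identity and monotone convergence, $\hat\varphi_p(k,e^{i\theta})$ converges in $L^2$ as $p\uparrow p_c$, and the limit satisfies the same infrared bound. The triangle is therefore the Fourier transform of an integrable function, and it vanishes at infinity. The three power laws follow from the triangle condition by \cite{an,ba}.
\end{proof}

\subsection{Remark}

Several of the tools have earlier sources. The relation between M\"obius functions and homology is classical~\cite{w}, and iterated Mayer--Vietoris bounds are used for monomial ideals in~\cite{sc}. Van der Hofstad and Sakai~\cite{hs05} gained a factor $1/2$ in the leading diagram by ordering bonds. The sequences counted in Lemma~\ref{lem:ladder} are close to the laces of~\cite{bs} and to the chains of \cite{a86,bh05}. Step~3 of the proof of Lemma~\ref{lem:bubble} is in the spirit of the reversed Simon--Lieb inequality~\cite{ps}.

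We prove nothing for $d\le4$, for site percolation, or for general step distributions. The only numerical inputs taken from elsewhere are the random-walk sums quoted in Appendix~\ref{app}. The remaining arithmetic can be checked with a calculator.

\subsection{Proof of the main result}

We use a bootstrap argument on the connected set $\mathcal P=\{(p,m):0\le p<p_c,\ 1\le m<m_p\}$. Put
\[
P=pm,\qquad Q=mq,\qquad G(x)=m^{t(x)}\varphi_p(x),\qquad \tilde G=\delta+Q\star G .
\]
For steps $a$ and $c$, define
\begin{gather*}
H_{a,c}(x)=\sum_{a'\ne a,\ c'\ne c}Q(a')G(x-a'-c')Q(c'),\qquad b_n=\max_{a,c,\ t(x)=n}H_{a,c}(x),\\
B(x)=\frac12\sum_{a,c}Q(a)G(x-a-c)Q(c)H_{a,c}(x),\\
T(w,c)=\sum_{a,x}Q(a)(\tilde G\star G)(x)H_{a,c}(a+x+w).
\end{gather*}
Thus $B$ is a bubble whose two lines have different first steps and different last steps. The bootstrap functions are $P$ and
\begin{gather*}
\Lambda=\sum_{n\ge2}(n-1)b_n,\qquad T=\max_c\Big[(1\vee P)T(c,c)\vee\sup_{t(w)\ge2}T(w,c)\Big],\\
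M_0=\sum_xB(x),\qquad M_1=\sum_x(t(x)-1)B(x),\\
M_2=\sum_{t(x)\ge3}\big||x|^2-1\big|B(x)\ \text{ on }\Z^d,\qquad M_2=\sum_x(|x|^2+1)B(x)\ \text{ on }\LL^d,\\
L_j=\max_{(A,A')}\ \sup_w\sum_x\varpi_j(x+w/2)A(x)A'(x+w)\qquad(j=0,1,2).
\end{gather*}
Here $\varpi_0=1$, $\varpi_1(x)=t(x)$ and $\varpi_2(x)=|x|^2$, and $(A,A')$ is either $(G,Q\star Q\star G)$ or $(Q\star G,Q\star G)$. The bootstrap hypothesis is
\begin{equation}\label{eq:hyp}
\begin{gathered}
P\le1.023,\qquad \Lambda\le1.38,\qquad T\le0.304,\\
M_0\le0.0229,\quad M_1\le0.1294,\quad M_2\le0.0835,\qquad L_0\le0.21,\quad L_1\le0.87,\quad L_2\le1.12 .
\end{gathered}
\end{equation}

\begin{proposition}[Continuity and initial conditions]\label{prp:cont}
The bootstrap functions are continuous on $\mathcal P$ and vanish at $(0,1)$.
\end{proposition}

\begin{proof}
At each point of $\mathcal P$ there is an $n\ge1$ with $\sum_{t(x)=n}G(x)<1$, and this sum is a polynomial in $(p,m)$. By submultiplicativity, $\sum_{t(x)=n}G(x)$ decays exponentially in $n$, locally uniformly in $(p,m)$. Since $|x|\le t(x)$ on the support of $G$, continuity follows. At $p=0$ we have $Q=0$.
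\end{proof}

\begin{proposition}[Bootstrap argument]\label{prp:boot}
Let $d\ge5$. If \eqref{eq:hyp} holds at $(p,m)\in\mathcal P$, then all its inequalities are strict, and \eqref{eq:main} holds for $|z|=m$.
\end{proposition}

By these propositions, the set on which \eqref{eq:hyp} holds is nonempty, closed and open in $\mathcal P$, so it equals $\mathcal P$. Theorem~\ref{thm:main} follows, because $|1-\xi|\le2|1-s\xi|$ for $|\xi|\le1$ and $s\in[0,1]$.

It remains to prove Proposition~\ref{prp:boot}, and we assume \eqref{eq:hyp} from now on. Section~\ref{sec:exp} bounds the expansion coefficients by the bootstrap functions. Section~\ref{sec:F} deduces bounds on the transform of $G$. Section~\ref{sec:rw} bounds the bootstrap functions by random-walk quantities, and Section~\ref{sec:num} evaluates them.

\section{Diagrammatic bounds on the expansion coefficients}\label{sec:exp}

\subsection{The expansion}

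Connectivity is a random partial order, with $y\le v$ if $y\to v$. For a vertex or a set $Z$, let $\up Z=\{v:Z\to v\}$. Fix a target vertex $x$, and discard all vertices later than $x$. For a finite set $U$ with $\up U=U$, let $C_j(U)$ be the real vector space spanned by the chains $y_0<\dots<y_j=x$ with $y_0\in U$. The boundary of a chain is the alternating sum of the chains obtained by deleting one of $y_0,\dots,y_{j-1}$. Let $\beta_j(U)$ be the $j$th Betti number of this complex.

If $x\notin U$, the complex is zero. Otherwise it is the augmented order complex of $\{y\in U:y<x\}$, shifted by one degree. Hence $\beta_0(U)=\one\{x\in\min U\}$, where $\min U$ is the set of minimal elements. If $\{y\in U:y<x\}$ is nonempty, then $\beta_1(U)+1$ is its number of components, comparable vertices being adjacent.

For $y<x$, the complex $C(\up y)$ is a cone and has no homology. Also, $C(U\cup U')=C(U)+C(U')$ and $C(U\cap U')=C(U)\cap C(U')$. Adding one generator at a time, we obtain from the Mayer--Vietoris sequence that
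\begin{equation}\label{eq:MV}
\beta_{j+1}(\up\{y_1,\dots,y_r\})\le\sum_{i=1}^r\beta_j\big(\up y_i\cap\up\{y_1,\dots,y_{i-1}\}\big)\qquad(j\ge0)
\end{equation}
for any list of vertices. Let $U_0=\{v:v>o\}$ and $\pi^{(N)}(x)=m^{t(x)}\EE\beta_N(U_0)$.

\begin{proposition}[Expansion]\label{prp:exp}
Let $\Pi=\sum_{N\ge1}(-1)^{N-1}\pi^{(N)}$. This is a finite sum at each vertex, it vanishes at times $0$ and $1$, and $(\delta-Q+\Pi)\star G=\delta$.
\end{proposition}

\begin{proof}
The convolution inverse of $\varphi_p$ is $\sum_{j\ge0}(-1)^j(\varphi_p-\delta)^{\star j}$. Disjoint time intervals are independent, so $(\varphi_p-\delta)^{\star(j+1)}(x)=\EE\dim C_j(U_0)$. By the Euler--Poincar\'e formula, the inverse equals $-\sum_{j\ge0}(-1)^j\EE\beta_j(U_0)$ at $x\ne o$. This is the expected M\"obius function of the interval $[o,x]$. Finally, $\EE\beta_0(U_0)=q(x)$, and $C_j(U_0)=0$ for $j\ge t(x)$.
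\end{proof}

\subsection{Diagrammatic bounds}

\begin{lemma}\label{lem:bubble}
We have $\pi^{(1)}+\pi^{(3)}\le B$ and $\pi^{(2)}+\frac13\pi^{(4)}\le B$ pointwise.
\end{lemma}

\begin{lemma}\label{lem:ladder}
For $N\ge4$ and $j=0,1,2$, we have $\sum_x\varpi_j(x)\pi^{(N)}(x)\le N^j2^{-N}L_jT^{N-1}$.
\end{lemma}

\subsection{Proof of lemmas}

Give all bonds independent uniform labels in $[0,1]$. The \emph{first path} from $y$ to $v$ is the occupied path whose labels, read forward in time, are lexicographically smallest. A subpath of a first path is a first path.

\begin{proof}[Proof of Lemma~\ref{lem:bubble}]
Let $y$ be a vertex and $Z\not\ni y$ a finite set, all at the same time, earlier than $x$. Put $U=\up y\cap\up Z$ and $h_j=h_j(y,Z)=\EE\beta_j(U)$, and let
\[
\Psi=\Psi(y,Z)=\sum_{w\ne w'}q(x-w)q(x-w')\PP(y\to w)\PP(Z\to w').
\]

\emph{Step 1.} We show that
\begin{equation}\label{eq:s1}
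h_0+2h_1\le\Psi .
\end{equation}
Count the ordered pairs $w\ne w'$ for which $(w,x)$ and $(w',x)$ are occupied, and $y\to w$ and $Z\to w'$ occur disjointly. By the BK inequality~\cite{bk}, the expected count is at most $\Psi$. If $x\in\min U$, then $\beta_1=0$, and paths from $y$ and $Z$ to $x$ meet only at $x$. So the count is at least one. Suppose instead that $\{v\in U:v<x\}$ has $r\ge1$ components, and choose a maximal element $w_i$ in each. The bonds $(w_i,x)$ are occupied. For $i\ne j$, paths $y\to w_i$ and $Z\to w_j$ cannot meet, since a common vertex would belong to both components. So the count is at least $r(r-1)\ge2\beta_1$.

\emph{Step 2.} List $\min U$ in order of time, breaking ties by a fixed rule. For $v\in\min U$, let $Z_v$ be the set of vertices at time $t(v)$ that are reached from the preceding elements of the list. Then $v\notin Z_v$. The event $v\in\min U$ and the set $Z_v$ depend only on bonds before time $t(v)$. Hence \eqref{eq:MV} gives
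\begin{equation}\label{eq:s2}
h_{j+1}\le\EE\sum_vh_j(v,Z_v),
\end{equation}
where the sum is over $v\in\min U$ with $t(v)<t(x)$.

\emph{Step 3.} We show that
\begin{equation}\label{eq:s3}
\EE\sum_v\Psi(v,Z_v)\le2(\Psi-h_0).
\end{equation}
Form a second configuration by resampling all bonds whose tails are in $\up y$, and write $\to'$ for its connections. It has law $\PP$ and is independent of the original states of the resampled bonds. Thus $\PP(y\to w,\,Z\to'w')=\PP(y\to w)\PP(Z\to w')$.

If $x\in\min U$, there are distinct occupied bonds $(w,x)$ and $(w',x)$ such that $y\to w$, $w\notin U$, and $Z\to w'$ by a path avoiding $\up y$. That path survives the resampling. Therefore
\[
\Psi-h_0\ge\sum_{w\ne w'}q(x-w)q(x-w')\PP(w\in U,\ Z\to'w'),
\]
and it suffices to prove, for fixed $w$ and $w'$, that
\begin{equation}\label{eq:key}
\sum_v\PP(v\in\min U,\ Z_v\to w')\,\varphi_p(w-v)\le2\,\PP(w\in U,\ Z\to'w').
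\end{equation}

Fix $v$. Let $\mathcal V$ be the set of vertices from which $v$ can be reached, and let $\Gamma$ be the union of the occupied paths from $Z$ to $v$. Let $\psi=\psi(\Gamma,\mathcal V)$ be the probability that, in a fresh configuration, some vertex of $(Z\cup\Gamma)\setminus\{v\}$ reaches $w'$ using only bonds with heads outside $\mathcal V$. This quantity is decreasing in $\mathcal V$.

Given $\mathcal V$ and the states of the bonds with heads in $\mathcal V$, the other bonds have their unconditioned law. A path from $Z$ to $w'$ through $Z_v$ avoids $v$, and its last vertex in $\mathcal V$, if there is one, belongs to $\Gamma$. Hence
\begin{equation}\label{eq:k1}
\PP(v\in\min U,\ Z_v\to w')\le\EE[\psi;\,v\in\min U].
\end{equation}

Let $E_v$ be the event that $v\in\min U$ and that the first path from $y$ to $w$ exists and passes through $v$. These events are disjoint, since minimal elements are incomparable, and each implies $w\in U$. On $E_v$, the graph $\Gamma$ meets $\up y$ only at $v$, so it survives the resampling. Condition in addition on the labels and on the original bonds with tails in $\up y$. This determines $E_v$, while in the second configuration the bonds with heads outside $\mathcal V$ still have their unconditioned law. Hence
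\begin{equation}\label{eq:k2}
\PP(w\in U,\ Z\to'w')\ge\sum_v\EE[\psi;E_v].
\end{equation}

To compare \eqref{eq:k1} and \eqref{eq:k2}, fix a path $\omega$ from $y$ through $v$ to $w$, and a possible value $\Gamma_0$ of $\Gamma$ that meets $\omega$ only at $v$. Condition on $\omega$ and $\Gamma_0$ being occupied, and put
\[
\Theta=\psi(\Gamma_0,\mathcal V)\,\one\{\Gamma=\Gamma_0,\ v\in\min U,\ \omega[y,v]\text{ and }\omega[v,w]\text{ are first paths}\}.
\]
The function $\Theta$ is decreasing in the remaining occupation variables and in the labels on $\omega$, and increasing in the other labels.

Suppose that $\Theta>0$ but $\omega$ is not the first path from $y$ to $w$. Then an occupied detour leaves $\omega$ before $v$, by a bond whose label is smaller than that of the bond of $\omega$ with the same tail, and first returns to $\omega$ after $v$. It avoids $\Gamma_0$, because it lies in $\up y$. For given first and last bonds, the existence of such a detour off $\omega\cup\Gamma_0$ has probability at most
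\[
\tfrac12q(a')\varphi_p(\xi-a'-c')q(c')\le0.0053,
\]
where $a'$ and $c'$ are the two steps and $\xi$ is the displacement of the detour. The sum of these probabilities is at most $\Lambda/2$, since at most $n-1$ time intervals of length $n$ contain $t(v)$ in their interior.

The absence of each such detour has the same monotonicity as $\Theta$. By Harris' inequality, requiring all of them to be absent multiplies the conditional expectation of $\Theta$ by at least $\exp(-1.003\Lambda/2)\ge1/2$. Summing over $\omega$ and $\Gamma_0$ gives
\[
\EE[\psi;E_v]\ge\tfrac12\EE[\psi;\,v\in\min U]\,\varphi_p(w-v).
\]
Together with \eqref{eq:k1} and \eqref{eq:k2}, this proves \eqref{eq:key}.

\emph{Step 4.} By \eqref{eq:s1}--\eqref{eq:s3}, $h_2\le\frac12\EE\sum_v\Psi(v,Z_v)\le\Psi-h_0$. Thus $h_0+h_2\le\Psi$ for every $(y,Z)$. Inserting this into \eqref{eq:s2} gives $h_1+h_3\le2\Psi$. Since $h_1\le\Psi/2$, it follows that $h_1+\frac13h_3\le\Psi$.

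Finally, apply \eqref{eq:MV} to $U_0$, listing the heads $a$ of the occupied bonds at $o$ in a fixed order. With $Z_a$ the set of heads preceding $a$, we get $\EE\beta_N(U_0)\le\EE\sum_ah_{N-1}(a,Z_a)$. Each unordered pair of heads occurs once, so a union bound over $Z_a$ and $m\ge1$ give $m^{t(x)}\EE\sum_a\Psi(a,Z_a)\le B(x)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ladder}]
We apply \eqref{eq:MV} with different lists. Put $y_{-1}=o$. Given an upward closed set $U_i\subset\{v:v>y_{i-1}\}$, consider the vertices $y_i\in U_i$ whose first path from $y_{i-1}$ meets $U_i$ only at its end. They generate $U_i$. List them in the lexicographic order of these paths. The intersection attached to $y_i$ in \eqref{eq:MV} is then
\[
U_{i+1}=\{v>y_i:\text{the first path from $y_{i-1}$ to $v$ avoids }y_i\}.
\]
Therefore $\beta_N(U_0)$ is at most the number of sequences $(y_0,\dots,y_N)$ obtained in this way with $y_N=x$.

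For such a sequence, let $\omega$ be the concatenation of the first paths from $y_{i-1}$ to $y_i$, $0\le i\le N$. Let $i\ge1$. Any vertex of $\omega$ from $y_{i-2}$ up to but excluding $y_i$ lies outside $U_i$, so its first path from $y_{i-2}$ follows $\omega$. The first path from $y_{i-2}$ to $y_i$, however, avoids $y_{i-1}$. It therefore leaves $\omega$ at some vertex $s_i\in\omega[y_{i-2},y_{i-1})$, by a bond with a smaller label than that of $\omega$, and returns only at $y_i$. Call this part the $i$th detour.

Detours $i$ and $i+1$ are disjoint, since otherwise $\omega[y_{i-1},y_i]$ would not be a first path. Nonconsecutive detours use bonds in disjoint time intervals. Cut $\omega$ into \emph{rungs} $\omega[s_{i+1},y_i]$, $1\le i<N$, and the $N$ complementary \emph{gaps}. Every rung, and the first and last gaps, have positive length. Detour $i$ spans rung $i-1$, gap $i$ and rung $i$, where rungs $0$ and $N$ are absent. Let $\xi_i$ be the average of the displacements of gap $i$ and detour $i$. Then $x=\sum_i\xi_i$, so
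\[
\varpi_j(x)\le N^{j-1}\sum_{i=1}^N\varpi_j(\xi_i).
\]

Fix the index $i$ that carries the weight. Specify the first and last bonds of every rung and detour, and the first and last bonds of $\omega$, with two exceptions. If $i=1$, we leave the last bond of detour $1$ unspecified. If $i=N$, we leave the last bond of $\omega$ unspecified. These data and $x$ determine the sequence. The $N$ label comparisons are independent of each other and of the configuration, and give a factor $2^{-N}$. The BK inequality bounds the rest by a product. We distribute $m^{t(x)}$ along $\omega$, and use $q\le Q$ and $\varphi_p\le G$ on the detours.

With the rungs fixed, gap $i$ and detour $i$ contribute at most $L_j$. Next, for $l=i+1,\dots,N$ in turn, sum over rung $l-1$, gap $l$ and detour $l$. The detour differs from $\omega$ in its first and last steps. If $l<N$ and rung $l$ has displacement $w$ and last step $c$, this sum is at most $T(w,c)$. If $l=N$, it is at most $\sum_cQ(c)T(c,c)$. Both are at most $T$. The indices $l=i-1,\dots,1$ are treated in the same way with time reversed.
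\end{proof}

\section{Bounds on the two-point function}\label{sec:F}

Write $\la=\hat D(k)$ and $X=(1-\la^2)^{-1}$, and for $|z|\le1$ put
\[
F(k,z)=\hat\varphi_p(k,mz)=\sum_{j\ge0}f_j(k)z^j,\qquad \|F\|_*^2=\sum_{j\ge0}(j+1)f_j(k)^2 .
\]
The norms $\|\cdot\|_r$ refer to normalized measure on $|z|=1$, with $k$ fixed. By parity, $F$ and $z\la$ are unchanged if we replace $z$ by $-z$ and add $\pi$ to all coordinates of $k$ (on $\Z^d$) or to one coordinate (on $\LL^d$); compare~\cite{chk}. In this section we may therefore assume $\la\ge0$, and on $\LL^d$ that all $\cos k_j\ge0$.

Let $\rho_x$ be the average of $\cos(k\cdot x)$ over the signed permutations of the spatial coordinates of $x$. Put $c_n=\sum_{t(x)=n}\Pi(x)\rho_x$ and $s=1-1/F(0,1)\in[0,1)$. Once $\Pi$ is known to be summable, Proposition~\ref{prp:exp} gives $P=s+\sum_x\Pi(x)$ and
\begin{equation}\label{eq:F}
\frac1F=1-\mu z-\sum_{n\ge2}c_n(z-z^n),\qquad \mu=P\la-\sum_nc_n=s\la+\sum_x\Pi(x)(\la-\rho_x).
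\end{equation}

\subsection{Upper bounds on the norms}

\begin{lemma}\label{lem:mom}
Let $\alpha=0.0234$ and $\epsilon=0.135$. Then $P<1.023$,
\[
\sum_x|\Pi(x)|\le\alpha,\qquad\sum_x(t(x)-1)|\Pi(x)|\le\epsilon,\qquad\sum_x|x|^2|\Pi(x)|\le0.137,
\]
and $-\alpha\le\mu\le s\la+0.092(1-\la)$ and $|\mu-s\la|\le0.161(1-\la)$.
\end{lemma}

\begin{lemma}\label{lem:disc}
Let $-\alpha\le\mu<1$, and let $(c_n)_{n\ge2}$ be real with $\sum|c_n|\le\alpha$ and $\sum(n-1)|c_n|\le\epsilon$. Put $a(z)=\sum c_n(z-z^n)$, $S=(1-\mu z)^{-1}$, $R=aS$, $F=S/(1-R)$ and $Y=(1-(\mu\vee0)^2)^{-1}$. Then $|R|\le r:=0.1371$ on the closed unit disc, and
\[
\|F\|_2^2\le1.158Y,\qquad\|F\|_*^2\le1.134Y^2+0.036Y,\qquad\|F\|_4^4\le2.422Y^3-0.974Y^2 .
\]
\end{lemma}

Since $1-\la\le|1-s\la z|$, these lemmas show that $|F|\,|1-s\la z|$ lies between $(1.161\cdot1.1371)^{-1}>3/4$ and $(0.839\cdot0.8629)^{-1}<7/5$. This is \eqref{eq:main}.

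For $\la<1$, put $\bar\mu=\la+0.092(1-\la)$. Partial fractions give
\[
Y\le\frac1{2(1-\bar\mu)}+\frac1{2(1+\la)}\le\frac{X-0.023}{0.908}.
\]
We substitute this in Lemma~\ref{lem:disc}, and use $X\ge1$ and $\|F\|_3^3\le\|F\|_2\|F\|_4^2$. With $K_2=1.276$ and $K_*=1.376$, the result is
\begin{equation}\label{eq:norms}
\begin{gathered}
\|F\|_2^2\le K_2X,\qquad\|F\|_*^2\le K_*X^2,\\
\|F\|_4^4\le\Xi:=3.236X^3-1.336X^2,\qquad\|F\|_3^3\le2.033X^2-0.419X .
\end{gathered}
\end{equation}

We also need derivatives in $k$. Normalize $\nabla$ by a factor $d^{-1/2}$ on $\LL^d$, so that on both lattices $-\Delta$ corresponds to multiplication by $|x|^2$, and $\Delta\la=-\la$. Let $J=1-1/F=Pz\la-\hat\Pi(k,z)$. Then $\nabla F=F^2\nabla J$ and $|\Delta J|\le P|\la|+0.137$. By reflection symmetry and $|\sin n\theta|\le|n||\sin\theta|$, we have $|\partial_j\hat\Pi|\le|\sin k_j|\sum_xx_j^2|\Pi(x)|$. Now $|\sin k_j|=d|\partial_j\la|$ on $\Z^d$, while $|\la\sin k_j|\le|\partial_j\la|$ on $\LL^d$. Therefore
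\begin{equation}\label{eq:grad}
\begin{gathered}
|\nabla F|\le1.16|\nabla\la||F|^2\ \text{ on }\Z^d,\qquad|\la\nabla F|\le1.16|\nabla\la||F|^2\ \text{ on }\LL^d,\\
|F\Delta F|\le(P|\la|+0.137)|F|^3+2|\nabla F|^2 .
\end{gathered}
\end{equation}

\subsection{Proof of lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:mom}]
Put $O=\pi^{(5)}+\pi^{(7)}+\cdots$ and $E=\frac23\pi^{(4)}+\pi^{(6)}+\pi^{(8)}+\cdots$. By Lemma~\ref{lem:bubble}, $-B-E\le\Pi\le B+O$. Summing Lemma~\ref{lem:ladder} under \eqref{eq:hyp} gives
\begin{gather*}
\sum(O+E)\le0.00032,\qquad\sum t(x)(O+E)\le0.0055,\qquad\sum|x|^2(O+E)\le0.0306,\\
\sum O\le0.00006,\qquad\sum|x|^2O\le0.0079 .
\end{gather*}
On $\Z^d$ at time $2$, the function $B$ equals $d(2d-1)(P/2d)^4$ at the spatial origin, equals $(P/2d)^4$ at the $2d(d-1)$ points with $|x|^2=2$, and vanishes elsewhere. Hence $\sum|x|^2B\le M_2+M_0$, which also holds trivially on $\LL^d$. The three moment bounds follow, as do $P<1+M_0+\sum O<1.023$ and $\mu\ge-\alpha$.

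Let $\kappa=1-\la$. We use $1-\prod_j\cos(k_jx_j)\le\sum_jx_j^2(1-\cos k_j)$. On $\Z^d$, it gives
\[
-\kappa\le\la-\rho_x\le(|x|^2-1)\kappa,
\]
and $\rho_x=\la$ when $|x|=1$. So the times $t\ge3$ contribute at most $(M_2+\sum|x|^2O+\sum E)\kappa\le0.092\kappa$ to $\mu-s\la$.

Time $2$ contributes a nonpositive amount. Indeed, with $q_0=p/2d$, the function $m^{-2}\Pi$ equals $q_0^4$ at the points with $|x|^2=2$ and vanishes at $|x|^2=4$. At the spatial origin it equals
\[
\EE(\mathrm{Bin}(2d,q_0^2)-1)_+\ge\tbinom{2d}2q_0^4-\tbinom{2d}3q_0^6\ge2d(d-1)q_0^4 .
\]

On $\LL^d$, we have $\la\sum_j(1-\cos k_j)\le\la\log(1/\la)\le\kappa$, so $\la(1-\rho_x)\le|x|^2\kappa$. Adding $\kappa(1-\rho_x)\le2\kappa$ gives $-\kappa\le\la-\rho_x\le(|x|^2+1)\kappa$. Hence $\mu-s\la\le(M_2+0.0079+0.00032)\kappa\le0.092\kappa$.

On both lattices, $|\mu-s\la|\le(0.137+\alpha)\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:disc}]
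Write $a=(1-z)\sum_{j\ge1}a_jz^j$, where $\sum|a_j|\le\epsilon$. On the unit circle,
\begin{equation}\label{eq:a}
|a|\le\epsilon|1-z|\wedge2\alpha,\qquad(zF)'=F^2(1+za'-a),\qquad|za'-a|\le\epsilon .
\end{equation}

If $\mu<0$, then $|R|\le0.05$ and $|1/F-1|\le3\alpha$. So $|F-1|\le0.076$ and $|(zF)'-1|\le0.32$. Hence $\|F\|_2^2\le\|F\|_*^2\le1+0.076\cdot0.32$ and $\|F\|_4^4\le1.35$, as required.

Let $\mu\ge0$. Then $|1-\mu z|$ is nondecreasing in $|1-z|$, and is at least $|\mathrm{Im}\,z|$. By \eqref{eq:a} and the maximum principle, $|R|\le\epsilon(1-\alpha^2/\epsilon^2)^{-1/2}\le r$. Put $h=(1-R)^{-1}$ and $e=F-S=SRh$. Then $|h|\le A:=1.159$.

We change variables to $\zeta=(z-\mu)/(1-\mu z)$. On the circle,
\[
|S|^2|dz|=Y|d\zeta|,\qquad S=Y(1+\mu\zeta),\qquad(1-z)S=\frac{1-\zeta}{1+\mu}.
\]
It follows that
\begin{equation}\label{eq:SR}
\|SR\|_2^2\le\frac{2\epsilon^2Y}{(1+\mu)^2},\qquad\|S^2R\|_2^2\le\epsilon^2\big(\tfrac12Y^3+\tfrac29Y^2\big).
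\end{equation}
For the second bound, the change of variables gives $\epsilon^2Y^3[\frac12+\frac32(\frac{1-\mu}{1+\mu})^2]$, which suffices if $\mu\ge\frac12$. If $\mu\le\frac12$, use $|R|\le4\alpha$ and $\|S\|_4^4=(1+\mu^2)Y^3$. Below, we write $R=R_0+R_1\zeta+\cdots$. These coefficients are real.

\emph{The $2$-norm.} The inner product of $F$ with $S$ is $F(\mu)=Y/(1-R_0)$, and $R_0\le\epsilon\mu/(1+\mu)$. With $\nu=1/(1+\mu)\in[\frac12,1]$, we get
\[
\|F\|_2^2=2F(\mu)-Y+\|e\|_2^2\le Y\Big[\frac2{1-\epsilon(1-\nu)}-1+2A^2\epsilon^2\nu^2\Big].
\]
The bracket is convex in $\nu$, and is less than $1.158$ at both endpoints.

\emph{The $4$-norm.} Let $\tau=(1+\mu^2)R_0+\mu R_1$. A direct calculation gives
\[
\tau=\sum_{j\ge1}a_j\mu^j\Big[\frac{1-\mu+\mu^2}{1+\mu}+j(1-\mu)\Big].
\]
If $\mu\ge\frac12$, the coefficient of $a_j$ is at most $\sup_{v\ge0}e^{-v}(\frac12+v)<0.6066$. If $\mu\le\frac12$, it is largest at $j=1$, where it is at most $\frac12$. Thus $\tau\le0.6066\epsilon$ and $\tau/(1+\mu^2)\le\epsilon/2$. By convexity of $(1-v)^{-2}$, the inner product of $F^2$ with $S^2$ satisfies
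\[
Y^3\Big[\frac{1+\mu^2}{(1-R_0)^2}+\frac{2\mu R_1}{(1-R_0)^3}\Big]\le Y^3(1+\mu^2)\Big(1-\frac\tau{1+\mu^2}\Big)^{-2}\le\|S\|_4^4+2.223\cdot0.6066\,\epsilon Y^3 .
\]
Also, $|F^2-S^2|\le(A+A^2)|S^2R|$. Expanding $\|F^2\|_2^2$ about $S^2$ and using \eqref{eq:SR}, we obtain
\[
\|F\|_4^4\le2Y^3-Y^2+0.3641Y^3+0.1142\big(\tfrac12Y^3+\tfrac29Y^2\big),
\]
which gives the stated bound.

\emph{The $*$-norm.} Let $\tau'=R_0+\mu R_1=(1+\mu^2)Ya(\mu)+\mu a'(\mu)$. It vanishes if $\mu=0$. For $\mu=e^{-v}$, the coefficient of $c_n$ in $\tau'$ is
\[
\sum_{j=1}^{n-1}\mu^j(1-\mu)\Big(\frac1{1+\mu}+j\Big)=\frac{1-e^{-nv}(\cosh v+n\sinh v)}{\sinh v}\le\frac{1-e^{-nv}(1+nv)}v\le0.3n .
\]
Hence $\tau'\le0.3(\epsilon+\alpha)$. By convexity, the $*$-inner product of $F$ with $S$ satisfies
\[
(zF)'(\mu)=Y^2\Big[\frac1{1-R_0}+\frac{\mu R_1}{(1-R_0)^2}\Big]\le\frac{Y^2}{1-\tau'} .
\]
Since $\|S\|_*^2=Y^2$, we get $\|F\|_*^2\le1.0998Y^2+\|e\|_*^2$.

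Now $\|e\|_*^2$ is the circle average of $\bar e\,(ze)'$, where $(ze)'=e(2S+e)+F^2(za'-a)$. We use $2\,\mathrm{Re}\,S=1+|S|^2/Y$, the Cauchy--Schwarz inequality and \eqref{eq:SR}:
\begin{align*}
\|e\|_*^2&\le A^2r^2Y+A^2Y^{-1}\|S^2R\|_2^2+\big(A^3r^2\|S\|_2+\epsilon A^2\|F\|_2\big)\|S^2R\|_2\\
&\le0.0253Y+0.0245\big(\tfrac12Y^2+\tfrac29Y\big)+0.0215\big(Y^2+\tfrac29Y\big).
\end{align*}
This completes the proof.
\end{proof}

\section{Diagrammatic bounds in terms of random-walk quantities}\label{sec:rw}

Let $\av{\cdot}$ denote the average over $k\in[-\pi,\pi]^d$, and let $K_1=1.023$. Put
\[
g=\la^2-u,\qquad\gamma=(1-2u)\la^2+u^2 .
\]
The choice $u=1/|\mathcal N|$ accounts for the restrictions $a'\ne a$ and $c'\ne c$ in $H_{a,c}$. Dropping these restrictions increases all the diagrams and corresponds to $u=0$. The next lemma holds with either choice.

\begin{lemma}\label{lem:rw}
For $n\ge2$, let $B_n=\sum_{t(x)=n}B(x)$. Then
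\begin{gather}
B_n\le\tfrac12K_1^{2n}\av{g^2\la^{2n-4}},\quad\sum_{j\ge n}B_j\le\tfrac12K_1^{2n}K_2\av{g^2\la^{2n-4}X},\quad M_1\le\tfrac12K_1^4K_*\av{g^2X^2},\label{eq:M}\\
T\le K_1^5K_2K_*^{1/2}\Big[\av{g^2X^2}\vee\big(\av{g^2X^2}\av{\gamma\la^2X^2}\big)^{1/2}\Big].\label{eq:T}
\end{gather}
For $n\ge1$, we have $b_{2n}\le K_1^{2n}\av{\gamma\la^{2n-2}}$. Moreover,
\begin{equation}\label{eq:Lam}
\begin{aligned}
\sum_{n\ge6}(n-1)b_n&\le K_1^6\av{\gamma\la^4(4K_*X^2+6K_2X-2)},\\
\Lambda&\le2K_1^2\av\gamma+K_1^4\av{\gamma\la^2(4K_*X^2+2K_2X)}.
\end{aligned}
\end{equation}
On $\Z^d$ and $\LL^d$, respectively,
\begin{align}
M_2&\le\tfrac12K_1^4\av{g^2\|\nabla F\|_2^2}+\tfrac12K_1^6\big(\av{g^2\la^2}-\tfrac25u_3\big)_++\sum_{n\ge4}B_n+K_1^8K_2u_2\ve_1^{(2)},\label{eq:M2}\\
M_2&\le\tfrac12K_1^4\big(\av{\la^4\|\nabla F\|_2^2}+3K_2\ve_1^{(2)}\big).\label{eq:M2b}
\end{align}
Finally, with $V_1=\av{\la^2\|\nabla F\|_2^2}$, $V_2=K_2\av{|\nabla\la|^2X}$ and $I_j=\av{\la^j\|F\|_3^3}$,
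\begin{equation}\label{eq:L}
\begin{gathered}
L_0\le K_1^2K_2\ve_1^{(1)},\qquad L_1\le K_1^2(1+\epsilon)I_2,\\
L_2\le K_1^2\Big[\tfrac32V_1+\tfrac12V_2+\sqrt{V_1V_2}+\tfrac12K_2\ve_1^{(1)}+\tfrac14K_1(I_2+I_4)+0.0685I_2\Big].
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let $G_n$ be the restriction of $G$ to time $n$. We use $G_{i+j}\le G_i\star G_j\le Q^{\star i}\star G_j$, and the identity
\begin{equation}\label{eq:ibp}
\av{\la^{2n-2}|\nabla\la|^2}=\frac{u_n}{2n-1},
\end{equation}
which follows from $\Delta\la=-\la$ by integration by parts.

\emph{The bubble.} The spatial Fourier transform of $B$ at time $j+2$ and momentum $l$ is
\[
\tfrac12P^4\av{\big(\la(k+\tfrac l2)\la(k-\tfrac l2)-u\la(l)\big)^2f_j(k+\tfrac l2)f_j(k-\tfrac l2)}.
\]
Setting $l=0$, after extracting steps where needed, gives \eqref{eq:M}. Applying $-\Delta_l$ at $l=0$ and integrating by parts gives
\[
\sum_{t(x)=j+2}|x|^2B(x)=\tfrac12P^4\av{g^2|\nabla f_j|^2+2(g^2-\la^2|\nabla\la|^2)f_j^2}.
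\]
Dropping the negative term gives \eqref{eq:M2b}. For \eqref{eq:M2}, subtract $B_{j+2}$ and keep the negative term only at $j=1$, where $f_1=P\la$. The absolute value in $M_2$ adds twice the values of $B$ at the spatial origin at times $n\ge4$. Their total is at most $P^8\sum_j\av{\la^4f_j}^2\le K_1^8K_2u_2\ve_1^{(2)}$.

\emph{The triangle.} The transform of $\tilde G$ has coefficients $\tilde f_j$ with $\sum\tilde f_j^2=1+P^2\la^2\|F\|_2^2\le K_1^2K_2X$. For $n\ge0$, the Cauchy--Schwarz inequality over pairs $(i,j)$ gives
\[
\sum_{i,j\ge0}|\tilde f_if_jf_{i+j+n}|\le\Big(\sum\tilde f_i^2\Big)^{1/2}\|F\|_2\|F\|_*\le K_1K_2K_*^{1/2}X^2 .
\]
In the Fourier representation of $T(w,c)$, the sum $\sum\tilde f_if_jf_{i+j+t(w)-1}$ is multiplied by $P^3g(\la-ue^{ik\cdot c})e^{-ik\cdot w}$. If $w=c$, symmetry replaces this factor by $P^3g^2$. If $t(w)\ge2$, extract one more step from the line $G$ in $H_{a,c}$, which gives a factor $P\la$. Then apply the Cauchy--Schwarz inequality in $k$, noting that $|\la-ue^{ik\cdot c}|^2$ averages to $\gamma$ over $c$. This proves \eqref{eq:T}.

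\emph{The sum $\Lambda$.} Let $\sigma_j$ be the squared $\ell^2$ norm of $\sum_{a'\ne a}Q(a')G_{j-1}(\cdot-a')$, which does not depend on $a$. Then $\sigma_{n+j}\le K_1^{2n}\av{\gamma\la^{2n-2}f_j^2}$ and $b_{i+j}\le\sqrt{\sigma_i\sigma_j}$. Hence $b_{2j}\le\sigma_j$ and $b_{2j+1}\le(\sigma_j+\sigma_{j+1})/2$. The two sums in \eqref{eq:Lam} are thus at most $\sum_{j\ge3}(4j-2)\sigma_j-2\sigma_3$ and $\sum_{j\ge1}(4j-2)\sigma_j$. We use $n=3$ in the first, and $n=2$ in the terms $j\ge2$ of the second.

\emph{The open bubbles.} The bounds on $L_0$ and $L_1$ follow from Fourier inversion and $|(zF)'|\le(1+\epsilon)|F|^2$. For $L_2$, the Fourier integrand is, up to a factor of modulus $P^2$,
\[
\tfrac12\la^2\big(|\nabla F|^2-\mathrm{Re}\,\bar F\Delta F\big)+
\begin{cases}
\frac12(\la^2+|\nabla\la|^2)|F|^2&[A=Q\star G],\\
\frac12(\la^2-|\nabla\la|^2)|F|^2-2i\la\nabla\la\cdot\mathrm{Im}(\bar F\nabla F)&[A=G].
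\end{cases}
\]
By \eqref{eq:grad}, its real part is bounded in absolute value by
\[
\mathcal R=\tfrac32\la^2|\nabla F|^2+\tfrac12(\la^2+|\nabla\la|^2)|F|^2+\tfrac12\la^2(P|\la|+0.137)|F|^3 .
\]
Its imaginary part is bounded by $\mathcal I=2|\la\nabla F||F\nabla\la|$. Since $\mathcal R\ge\frac34\mathcal I$, its modulus is at most $\mathcal R+\frac12\mathcal I$. Integrate, using the Cauchy--Schwarz inequality and $|\la|^3\le(\la^2+\la^4)/2$.
\end{proof}

\section{Completing the bootstrap argument}\label{sec:num}

\begin{proof}[Proof of Proposition~\ref{prp:boot}]
Section~\ref{sec:F} proved \eqref{eq:main} and $P<1.023$. We now evaluate Lemma~\ref{lem:rw}, using \eqref{eq:norms}, \eqref{eq:grad} and Appendix~\ref{app}. Note that $\av{\la^{2\nu}X^i}=\ve_i^{(\nu)}$ for $i=1,2$. With $\ell=\sum_{n\ge1}u_n/(2n-1)$, identity \eqref{eq:ibp} gives
\[
\av{|\nabla\la|^2X}=\ell,\quad\av{|\nabla\la|^2X^2}=\tfrac12(\ve_1^{(1)}+\ell),\quad\av{|\nabla\la|^2X^3}=\tfrac14\ve_2^{(1)}+\tfrac38(\ve_1^{(1)}+\ell).
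\]

\emph{The lattice $\Z^5$.} Take $u=0.1$, so that $g=0.9-X^{-1}$. By Appendix~\ref{app},
\[
0.156308\le\ve_1^{(1)}\le0.1563083,\qquad\ve_2^{(1)}\le0.38995,\qquad\ell\le0.113 .
\]
Each average below is affine in these three numbers, with nonnegative coefficients for $\ve_2^{(1)}$ and $\ell$. We find
\begin{gather*}
\av{g^2}=0.017,\qquad\av{g^2\la^2}=0.0065,\qquad\av{g^2\la^4}\le0.00361,\qquad\av{g^2\la^6X}\le0.00951,\\
\av\gamma=0.09,\qquad\av{\gamma\la^2}=0.0226,\qquad\av{\gamma\la^4}=0.00899,\qquad\av{\gamma\la^4X}\le0.02401,\\
\av{g^2X^2}\le0.17112,\qquad\av{\gamma\la^2X^2}\le0.19082,\qquad\av{\gamma\la^4X^2}\le0.14421,\\
\av{g^2|\nabla\la|^2\Xi}\le0.0941,\qquad\av{\la^2|\nabla\la|^2\Xi}\le0.1777 .
\end{gather*}
In particular, $B_4+\sum_{n\ge5}B_n\le0.00979$, $V_1\le0.2392$, $V_2\le0.1442$, $I_2\le0.728$ and $I_4\le0.452$. Counting walks of lengths $3$ and $5$ gives $\|D^{*3}\|_\infty=0.027$ and $\|D^{*5}\|_\infty=0.0109$, and $b_n\le K_1^n\|D^{*n}\|_\infty$. Therefore
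\begin{align*}
\Lambda&\le0.09K_1^2+0.054K_1^3+0.0678K_1^4+0.0436K_1^5+0.9596K_1^6<1.376,\\
T&\le1.6771\sqrt{0.17112\cdot0.19082}<0.3031,\\
M_0&\le0.00931+0.00373+0.00979<0.0229,\\
M_1&\le0.5477\cdot1.376\cdot0.17112<0.129,\\
M_2&\le0.06934+0.00123+0.00979+0.00233<0.0827,\\
L_0&<0.209,\qquad L_1<0.865,\\
L_2&\le1.04653\,(0.3588+0.0721+0.1858+0.0998+0.3018+0.0499)<1.119 .
\end{align*}
All the inequalities in \eqref{eq:hyp} are thus strict.

\emph{The other lattices.} Take $u=0$. On $\Z^d$ with $d\ge6$, and on $\LL^d$ with $d\ge5$, Appendix~\ref{app} gives
\[
u_1\le\tfrac1{12},\qquad u_2\le0.0191,\qquad\ve_1^{(2)}\le0.0337,\qquad\ve_1^{(3)}\le0.0146,\qquad\ve_2^{(2)}\le0.113 .
\]
By \eqref{eq:M}--\eqref{eq:Lam}, we get $\Lambda<0.96$, $T<0.19$, $M_0=B_2+\sum_{n\ge3}B_n<0.0212$ and $M_1<0.086$. The bounds on $L_0$ and $L_1$ are no larger than on $\Z^5$, since $I_2\le1.614\ve_2^{(1)}+0.419\ve_2^{(2)}$.

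On $\Z^d$, the bound on $L_2$ is increasing in each $u_n$, so it is also no larger than on $\Z^5$. By \eqref{eq:ibp}, $\av{\la^4|\nabla\la|^2X^3}\le\frac14\ve_2^{(2)}$. Hence \eqref{eq:M2} gives
\[
M_2\le0.0674+\tfrac12K_1^8K_2\ve_1^{(3)}+0.0024<0.082 .
\]

On $\LL^d$, we have $\av{\la^2|\nabla\la|^2X^3}\le\frac14\ve_2^{(2)}+\frac18\ve_1^{(2)}\le0.0184$ and $\av{|\nabla\la|^2X^3}\le0.0634$. Using $\Xi\le3.236X^3$ in \eqref{eq:M2b} and \eqref{eq:L}, we get $M_2<0.077$ and $L_2<0.78$. This completes the proof.
\end{proof}

\appendix
\section{Random-walk quantities}\label{app}

On $\LL^d$, the number $u_n=(\binom{2n}n4^{-n})^d$ decreases in $d$. For $d=5$, \cite[Appendix~A]{chk} gives
\[
\ve_1^{(1)}\le0.0469,\quad\ve_1^{(2)}\le0.0156,\quad\ve_1^{(3)}\le0.0082,\quad\ve_2^{(1)}\le0.1126,\quad\ve_2^{(2)}\le0.0658 .
\]

On $\Z^d$, the function $\hat D$ in dimension $d+1$ is an average of $d+1$ copies of $\hat D$ in dimension $d$. So $u_n$ decreases in $d$ by Jensen's inequality. Hara, Slade and Sokal \cite[Table~2, first row]{hss} computed rigorously that $2d/(1+\ve_1^{(1)})$, truncated to six decimals, equals $8.648213$ for $d=5$ and $10.743414$ for $d=6$. Also,
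\[
u_n=\binom{2n}n\frac{W_n}{(2d)^{2n}},\qquad W_n=\sum_{n_1+\dots+n_d=n}\binom n{n_1,\dots,n_d}^2 .
\]

Let $d=5$. Then $W_1,\dots,W_{10}$ are
\[
5,\ 45,\ 545,\ 7885,\ 127905,\ 2241225,\ 41467725,\ 798562125,\ 15855173825,\ 322466645545 .
\]
Hence $\sum_{n\le10}nu_n\le0.2683993$, $\ve_1^{(11)}\le0.0037772$ and $\ell\le0.11277+\ve_1^{(11)}/21<0.113$.

To bound $\ve_2^{(11)}=\av{\la^{22}X^2}$, let $\kappa=1-|\la|$ and $y=1-\la^2$. Where $\la>0$, the substitution $v_j=2\sin(k_j/2)$ gives $\kappa=\sum v_j^2/10$, and for $\kappa\le0.3$ its Jacobian is at most $(1-\frac52\kappa)^{-1/2}$. The region $\la<0$ is symmetric. For $\kappa\le0.3$, the density of $y$ is therefore at most
\[
\frac{5^{5/2}}{12\pi^3}\,\frac{y^{3/2}}{(1-\kappa)(1-\frac\kappa2)^{3/2}(1-\frac52\kappa)^{1/2}}\le\frac{5^{5/2}}{12\pi^3}\,\frac{y^{3/2}(1+y^2)}{(1-y)^{3/2}} .
\]
After squaring, this inequality reduces to $\frac32-2\kappa+\frac{11}{16}\kappa^2\le(4-10\kappa)(1-\frac\kappa2)^5(2+y^2)$. That holds on $[0,0.3]$, because $(1-\frac\kappa2)^5(2+y^2)\ge1$ there. For $\kappa>0.3$ we use $\la^2\le0.49$. With $\mathrm B$ the beta function, we obtain
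\[
\ve_2^{(11)}\le\frac{5^{5/2}}{12\pi^3}\Big[\mathrm B(\tfrac12,\tfrac{21}2)+\mathrm B(\tfrac52,\tfrac{21}2)\Big]+\frac{0.49^8}{0.51^2}u_3\le0.083778 .
\]
Thus $\ve_2^{(1)}=\sum_{n\le10}nu_n+10\ve_1^{(11)}+\ve_2^{(11)}\le0.38995$.

Let $d=6$. Then $u_1=1/12$, $u_2=396/12^4$, $u_3=19920/12^6$ and $\ve_1^{(1)}\le0.116964$. Since $|\nabla\la|^2\le(1-\la^2)/6$, identity \eqref{eq:ibp} gives
\[
\sum_{n\ge4}\frac{2n-9}8u_n\le\av{\la^6|\nabla\la|^2X^3}\le\frac16\sum_{n\ge3}(n-2)u_n .
\]
Rearranging, we get $\ve_2^{(2)}\le u_2+4u_3+\frac{17}2\ve_1^{(4)}<0.113$.

\begin{thebibliography}{99}
\bibitem{ab} M. Aizenman and D. J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108 (1987).
\bibitem{an} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36 (1984).
\bibitem{a86} D. J. Anick. On the homology of associative algebras. \emph{Trans. Amer. Math. Soc.} 296 (1986).
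\bibitem{bh05} E. Babson and P. Hersh. Discrete Morse functions from lexicographic orders. \emph{Trans. Amer. Math. Soc.} 357 (2005).
\bibitem{ba} D. J. Barsky and M. Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.} 19 (1991).
\bibitem{bk} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).
\bibitem{bh} S. R. Broadbent and J. M. Hammersley. Percolation processes I. \emph{Proc. Cambridge Philos. Soc.} 53 (1957).
\bibitem{bs} D. Brydges and T. Spencer. Self-avoiding walk in 5 or more dimensions. \emph{Comm. Math. Phys.} 97 (1985).
\bibitem{chk} L.-C. Chen, S. Handa and Y. Kamijima. Mean-field behavior of nearest-neighbor oriented percolation on the BCC lattice above $8+1$ dimensions. arXiv:2106.14211.
\bibitem{fh} R. Fitzner and R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} 22 (2017).
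\bibitem{hs92} T. Hara and G. Slade. Self-avoiding walk in five or more dimensions I. \emph{Comm. Math. Phys.} 147 (1992).
\bibitem{hss} T. Hara, G. Slade and A. D. Sokal. New lower bounds on the self-avoiding-walk connective constant. \emph{J. Stat. Phys.} 72 (1993); arXiv:hep-lat/9302003.
\bibitem{hs05} R. van der Hofstad and A. Sakai. Critical points for spread-out self-avoiding walk, percolation and the contact process above the upper critical dimensions. \emph{Probab. Theory Related Fields} 132 (2005).
\bibitem{k22} Y. Kamijima. The lace expansion for nearest-neighbor oriented percolation (in Japanese). Conference report, Hokkaido University (2022).
\bibitem{ny} B. G. Nguyen and W.-S. Yang. Triangle condition for oriented percolation in high dimensions. \emph{Ann. Probab.} 21 (1993).
\bibitem{o80} S. P. Obukhov. The problem of directed percolation. \emph{Physica A} 101 (1980).
\bibitem{ps} R. Panis and B. Schapira. On reversing the Simon--Lieb inequality in high-dimensional percolation. arXiv:2605.30299.
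\bibitem{sc} E. S\'aenz-de-Cabez\'on. Multigraded Betti numbers without computing minimal free resolutions. \emph{Appl. Algebra Engrg. Comm. Comput.} 20 (2009).
\bibitem{s02} A. Sakai. Hyperscaling inequalities for the contact process and oriented percolation. \emph{J. Stat. Phys.} 106 (2002).
\bibitem{w} M. L. Wachs. Poset topology: tools and applications. arXiv:math/0602226.
\end{thebibliography}

\end{document}
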